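\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\shear}{shear}
\DeclareMathOperator{\tim}{time}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Mixing flows on surfaces with singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed orientable surface of genus at least two we construct a smooth area-preserving flow that is mixing and has purely singular spectrum. Smooth flows with these two properties were known in dimension three and higher. The spectrum can in fact be made singular with respect to any prescribed measure whose Fourier transform vanishes at infinity.

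The orbit foliation is the limit of a sequence of pairs of disjoint curves. Each pair is obtained from the preceding one by a local rule involving high powers of Dehn twists.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Brock, Leininger, Modami and Rafi \cite{BLMR}, generalizing an example of Leininger, Lenzhen and Rafi \cite{LLR}, obtain laminations as limits of sequences of curves that obey a local rule. Neighboring curves are disjoint, and each new curve comes from a curve of bounded complexity by a high power of a Dehn twist about an earlier one. Disjoint curves then coexist for a long time while carrying different statistics, and lengths can be estimated by adding the contributions of the annuli that a curve crosses. Those authors use this scheme to compute limit sets of Teichm\"uller geodesics.

Here we apply it to the spectral theory of smooth flows. A measure-preserving flow is mixing when the spectral measures of functions of mean zero have Fourier transforms vanishing at infinity. Absolute continuity of these measures is sufficient for this, but not necessary. Fayad \cite{Fay} gave the first smooth examples that are mixing and have singular spectrum, on tori of dimension at least three. His flows shear two transverse directions in turn, and a surface has only one. The spectral type of surface flows is a long-standing problem (see \cite[\S6]{KT} and the introduction of \cite{CFKU}), and to our knowledge the following case of it has remained open.

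\begin{question}
Can a smooth area-preserving flow on a surface be mixing and have singular spectrum?
\end{question}

We show that it can.

\begin{thm}\label{thm:main}
Every closed orientable surface of genus $g\geq2$ carries a $C^\infty$ flow that preserves a smooth positive area form, is mixing, and has purely singular spectrum. Its fixed points are nondegenerate saddles, and it has no saddle connections.
\end{thm}

Lebesgue measure plays no special role in the proof. Recall that a probability measure $\nu$ on $\R$ is a \emph{Rajchman measure} if its Fourier transform vanishes at infinity.

\begin{thm}\label{thm:rajchman}
Given a Rajchman measure $\nu$, the flow in Theorem~\ref{thm:main} can be chosen so that all of its spectral measures are also singular with respect to $\nu$.
\end{thm}

\noindent Both theorems are proved in \S\ref{sec:construction}, along with the following consequence. Two flows are called \emph{spectrally disjoint} if their spectral measures on functions of mean zero are mutually singular.

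\begin{cor}\label{cor:main}
Every closed orientable surface of genus $g\geq 2$ carries
\begin{enumerate}
\item a $C^\infty$ area-preserving diffeomorphism that has singular spectrum and is mixing of all orders,
\item a $C^\infty$ area-preserving mixing flow that is spectrally disjoint from any given mixing flow on a standard probability space, and
\item uncountably many $C^\infty$ area-preserving mixing flows that are pairwise spectrally disjoint.
\end{enumerate}
\end{cor}

The dimension cannot be lowered, since a circle diffeomorphism preserving a smooth positive density is conjugate to an isometry. Our method does not apply in genus one, and we do not determine the spectral multiplicity of our examples.

The flows are limits of periodic flows with two cylinders of closed orbits: a \emph{sea}, which has most of the area, and an \emph{island}. Mixing is caused by the variation of the period across the sea, which is measured by a number $\Lambda$. We use three rules for passing from one pair of cylinders to the next. One makes $|\Lambda|$ as large as we like, and another prepares the way for it. The third replaces the sea by a much longer one and hardly changes $\Lambda$. In each sea the period has a critical point, and around it lies an annulus on which the flow is nearly periodic. The measure of this annulus is small, but it is bounded below in terms of $\Lambda$. Repeating the third rule therefore produces enough nearly independent annuli to cover most of the surface, and this forces the spectrum to be singular.

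Mixing surface flows go back to Kochergin \cite{Koc}, who used degenerate saddles. With nondegenerate saddles, mixing typically holds on minimal components bounded by saddle loops \cite{SK,Rav} and typically fails for minimal flows \cite{Ulc}. Chaika and Wright \cite{CW} found an exceptional minimal mixing flow in genus five. As for the spectrum, Fayad, Forni and Kanigowski \cite{FFK} proved that it is countable Lebesgue for a class of Kochergin flows. Singular spectrum was established for special examples by Fr\k{a}czek and Lema\'nczyk \cite{FL}, for typical flows in genus two with isomorphic saddles in \cite{CFKU}, and for typical minimal flows in every genus by Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU}. None of these flows with singular spectrum is mixing. We refer to \cite{UlcICM} for a survey.

Several ideas below are borrowed. The local twisting rule and the summation over crossed annuli are adapted from \cite{BLMR}, although our curves do not satisfy the precise conditions of that paper and we use none of its theorems. The idea of obtaining shear from non-minimal approximants that see the saddles asymmetrically is due to Chaika and Wright \cite{CW}. Proposition~\ref{prop:mixing} is a form of Kochergin's shearing argument, written with coboundaries as in \cite{FU}. The use of nearly periodic sets of small measure to prove singularity is due to Fayad \cite{Fay}, and the passage to the limit follows Anosov and Katok \cite{AK}.

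\section{Background}\label{sec:background}

\begin{notation}
The letter $C$ and the constant implied in $O(\cdot)$ depend only on the data fixed in \S\ref{subsec:flows}, and may change from line to line. Further dependence is shown by subscripts. Unless another limit is indicated, $o(1)$ denotes a quantity that tends to $0$ with the parameter $\ep$ of \S\ref{subsec:moves}, all earlier choices being fixed.
\end{notation}

\subsection{Flat structures and flows}\label{subsec:flows}
See \cite{Zor} for basic facts on translation surfaces. Let $M$ be a Riemann surface of genus two, and let $\eta_0+i\beta$ be a holomorphic $1$--form on $M$ with two simple zeros. We specify it in \S\ref{subsec:example}, and we write $\Sigma$ for its set of zeros. Near $p\in\Sigma$ the form is $z\,dz$, and $\zeta=z^2/2$ is a two-to-one flat coordinate.

Fix a smooth positive area form $\omega$ of total mass one that equals $c_p$ times the Euclidean area form of $z$ on a disk $U_p$ about $p$. \emph{We require the two constants $c_p$ to be different}, and we write $c$ for their sum.

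Choose a vector space of smooth closed $1$--forms that vanish on both disks and which maps isomorphically to $H^1(M,\Sigma;\R)$. In its translate through $\eta_0$, let $\B$ be a closed ball about $\eta_0$, so small that $\eta\wedge\beta>0$ on $M\setminus\Sigma$ for every $\eta\in\B$.

Each $\eta\in\B$ defines a translation structure with $dx=\eta$ and $dy=\beta$. Let $H$ and $V$ be its unit horizontal and vertical vector fields, $dA$ its area form, and $D$ the flat distance to $\Sigma$. Write $\omega=\rho\,dA$. On $U_p$ we have $\rho=c_p/(2|\zeta|)$, whatever $\eta$ is. Hence
\begin{equation}\label{eq:rho}
\frac1C\leq\rho\leq\frac CD,\qquad |H\rho|\leq \frac{C\rho}D,\qquad |H^2\rho|\leq \frac C{D^3},
\end{equation}
and $\omega(E)\leq C\sqrt{\Area(E)}$ for every measurable set $E$. Here and below, $\Area$ means flat area.

The \emph{flow of $\eta$} is the flow $\varphi_t$ of the vector field $X=V/\rho$. Since $\iota_X\omega=-\eta$, this field extends smoothly to $M$, depends smoothly on $\eta$, and preserves $\omega$. It vanishes exactly on $\Sigma$, where it has nondegenerate saddles.

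Finally, fix $g\geq2$, put $d=g-1$, and let $\chi\colon H_1(M;\Z)\to\Z/d\Z$ be the surjection specified in \S\ref{subsec:example}. The corresponding unbranched cover $\widehat M$ has genus $g$. We lift all of the above to $\widehat M$, keeping the notation, and we normalize the lift of $\omega$ to have mass one.

\subsection{Shear}
For a vertical segment $\ell$ that avoids $\Sigma$, put
\[ \tim(\ell)=\int_\ell\rho\,dy,\qquad \shear(\ell)=\int_\ell H\rho\,dy .\]
Let $\ell_t(z)$ be the orbit segment from $z$ to $\varphi_t(z)$, and set $v_t(z)=\shear(\ell_t(z))$. The function $v_t(z)$ is continuous in $(\eta,t,z)$ for $z\notin\Sigma$. Differentiating the identity $\tim(\ell_t(z))=t$ along $H$ shows that the flat length of $\ell_t(z)$ has derivative $-v_t(z)/\rho(\varphi_tz)$. Consequently
\begin{equation}\label{eq:derivative}
(\varphi_t)_*H=H-v_tX,\qquad
Hv_t(z)=\int_{\ell_t(z)}H^2\rho\,dy-\frac{H\rho}{\rho}(\varphi_tz)\,v_t(z).
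\end{equation}

For small $r$, the \emph{box} about $p$ is the subset of $U_p$ on which the real and imaginary parts of $\zeta$ lie in $(-r,r)$. A \emph{pass} is a vertical segment of length $2r$ across a box, on which the real part of $\zeta$ is some $x\neq0$. Direct integration gives
\begin{equation}\label{eq:pass}
\tim=c_p\sinh^{-1}(r/|x|),\qquad \shear=-\frac{c_p}{x}+O_r(1).
\end{equation}

\subsection{Cylinders}
We call $\eta$ \emph{periodic} if every vertical leaf is closed or is a saddle connection. There are then four vertical saddle connections, which we call \emph{edges} and orient upward. They cut $M$ into cylinders.

A cylinder $Z$ has a width $w_Z$, a circumference $q_Z$ and an upward oriented core $\gamma_Z$. The \emph{level} $h\in(0,w_Z)$ of a point of $Z$ is its distance from the left boundary. For $0<\kappa<\frac14$ put
\[ Z[\kappa]=\{\kappa w_Z\leq h\leq(1-\kappa)w_Z\},\qquad\text{so that}\qquad \omega(Z\setminus Z[\kappa])\leq C\sqrt\kappa. \]
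Let $T_Z(h)$ be the time of the closed leaf at level $h$. Then $T_Z'(h)$ is the shear of that leaf, and $\omega(Z)=\int T_Z\,dh$.

A \emph{corner} of $Z$ is a passage of its boundary through a point $p\in\Sigma$. Let $c^-(Z)$ and $c^+(Z)$ be the sums of $c_p$ over the corners on the left and on the right boundary. By \eqref{eq:pass},
\begin{equation}\label{eq:Tprime}
T_Z'(h)=-\frac{c^-(Z)}{h}+\frac{c^+(Z)}{w_Z-h}+O_\eta(1).
\end{equation}

\subsection{Spectral measures}
The spectral measure $\sigma_F$ of $F\in L^2(\omega)$ is defined by $\langle F\circ\varphi_t,F\rangle=\int e^{it\xi}\,d\sigma_F(\xi)$. The flow has \emph{purely singular spectrum} if every $\sigma_F$ is singular with respect to Lebesgue measure. We write $L^2_0$ for the space of functions of mean zero, and $\|\cdot\|$ for the $L^2$ norm.

\section{Sequences of curves}\label{sec:sequence}

In this section we describe the rule that produces one pair of disjoint curves from another. The curves are the cores of the two cylinders of a periodic form.

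\subsection{Motivating example}\label{subsec:example}
Take two flat tori whose vertical leaves are closed. Slit them along vertical segments of the same length, each shorter than a closed leaf, and glue the slits crosswise. This is our form $\eta_0+i\beta$. It is balanced in the following sense.

\begin{definition}
Let $\eta$ be periodic with two cylinders, the \emph{sea} $S$ and the \emph{island} $I$.
\begin{enumerate}[(i)]
\item The form is \emph{balanced} if its edges can be named $a,b,e,e^*$ so that the right and left boundaries of $S$ are $(a,e)$ and $(b,e)$, and those of $I$ are $(b,e^*)$ and $(a,e^*)$. We require that $a$ and $b$ run from one zero to the other, and that $e$ and $e^*$ run in the opposite direction.
\item The form is \emph{unbalanced} if each boundary of $S$ is a single edge, these two edges are loops at different zeros, and the other two edges join the zeros, one in each direction.
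\end{enumerate}
\end{definition}

We write $w$, $q$ and $T$ for $w_S$, $q_S$ and $T_S$. The core of the sea of $\eta_0$ is nonseparating, so we may choose $\chi$ with $\chi(\gamma_S)=1$.

Suppose $\eta$ is balanced. Then $c^-(S)=c^+(S)=c$. Remove a segment of small length $r$ from each end of $a$ and of $b$, and call the resulting segments $a_r$ and $b_r$. By \eqref{eq:pass},
\begin{equation}\label{eq:Lambda}
\Lambda(\eta):=\lim_{h\to0}\big(T(w-h)-T(h)\big)=\tim(a_r)-\tim(b_r).
\end{equation}

Suppose instead that $\eta$ is unbalanced. Each zero contributes two left and two right corners in all, so
\begin{equation}\label{eq:Delta}
\Delta:=c^+(S)-c^-(S)=c^-(I)-c^+(I).
\end{equation}
Up to sign, $\Delta$ is the difference of the two constants $c_p$. In particular $\Delta\neq0$.

\subsection{The local rule}\label{subsec:moves}
Let $\eta$ lie in the interior of $\B$ and be periodic with two cylinders $P$ and $Q$. Suppose that it has an edge $a$ with $P$ on the left and $Q$ on the right, an edge $b$ with $Q$ on the left and $P$ on the right, and an edge $e$ with $P$ on both sides. Suppose also that the fourth edge $e^*$ has the same cylinder on both sides.

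Choose an arc $\alpha_P$ across $P$, from the initial point of $e$ on the left boundary to the initial point of $e$ on the right boundary. Choose an arc $\alpha_Q$ across $Q$, from the initial point of $a$ to the initial point of $b$. The four edges and the two arcs generate $H_1(M,\Sigma)$, with the single relation $a=b$.

Fix integers $m\geq1$ and $n\geq0$. For small $\ep>0$ put $\ep_P=(m+n)\ep$ and $\ep_Q=n\ep$, and define $\eta_\ep\in\B$ by its periods:
\begin{equation}\label{eq:periods}
\begin{gathered}
\eta_\ep(e)=-m\ep,\qquad \eta_\ep(a)=\eta_\ep(b)=-n\ep,\qquad \eta_\ep(e^*)=0,\\
\eta_\ep(\alpha_Z)=N_Z\,\ep_Z\quad\text{for } Z=P,Q.
\end{gathered}
\end{equation}
Here $N_Z$ is any integer within $d$ of $w_Z/\ep_Z$. If $n=0$ we set $\eta_\ep(\alpha_Q)=w_Q$ instead. In either case $\eta_\ep-\eta=O_{\eta,m,n}(\ep)$.

For small $\ep$ the edges persist as disjoint saddle connections of $\eta_\ep$, close to the original ones. They cut $M$ into annuli $P^\ep$ and $Q^\ep$. The universal cover of $Z^\ep$ develops onto a strip between two broken lines, invariant under translation by $(-\ep_Z,q_Z)$. Going upward, the broken lines move to the left or stay vertical. Thus if $\ep_Z>0$, a vertical line that misses the vertices enters the strip once, through the left boundary, and leaves it once, through the right boundary.

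The closed form $\eta_\ep+(\ep_Z/q_Z)\beta$ has zero period on $\gamma_Z$. Let $h^\ep$ be its primitive on $Z^\ep$, normalized to vanish at a chosen left corner. We call $h^\ep$ the level in $Z^\ep$. It increases along vertical leaves at the constant rate $\ep_Z/q_Z$, and it converges to $h$ as $\ep\to0$. It equals $O_{\eta,m,n}(\ep)$ on the left boundary and $w_Z+O_{\eta,m,n}(\ep)$ on the right. We define $Z^\ep[\kappa]$ by the same inequalities as $Z[\kappa]$, with $h^\ep$ in place of $h$.

\begin{lem}\label{lem:rule}
For small $\ep$, the form $\eta_\ep$ is periodic with two cylinders $P'$ and $Q'$. The cylinder $P'$ has width $m\ep$, each of its leaves crosses $e$ and $P^\ep$ once, and
\[ \Area(P')=\tfrac m{m+n}\Area(P)+o(1).\]
\begin{enumerate}
\item If $n=0$, then $Q'=Q^\ep$. The edges $a,b,e^*$ persist, and the boundaries of $P'$ are those of $P$ with $e$ replaced by a new edge.
\item If $n>0$, then $Q'$ has width $n\ep$, and each of its leaves crosses $P^\ep$ once and $Q^\ep$ once. The edge $e^*$ persists, and there are three new edges:
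\[
\begin{array}{c|c|c|c|c}
 &\text{from the start of}&\text{to the end of}&\text{left side}&\text{right side}\\ \hline
e_1&e&a&P'&Q'\\
e_2&b&e&Q'&P'\\
e_3&a&b&Q'&Q'
\end{array}
\]
The right boundary of $P'$ consists of $e_1$ together with any edge that comes after $a$ and before $e$ on the right boundary of $P$. Its left boundary consists of $e_2$ together with any edge that comes after $e$ and before $b$ on the left boundary of $P$.
\end{enumerate}
The lengths of the new edges tend to infinity as $\ep\to0$.
\end{lem}

\begin{proof}
Develop $P^\ep$ so that a lift of the initial point of $e$ on the left boundary has abscissa $0$. By \eqref{eq:periods}, so does a lift of the initial point of $e$ on the right boundary. Modulo $\ep_P$, the lifts of $e$ on both boundaries therefore lie over the interval $(-m\ep,0)$. The lifts of $b$ on the left and of $a$ on the right lie over $(0,n\ep)$.

A leaf that enters through $e$ thus leaves through the same point of $e$, and these leaves fill a cylinder $P'$. Its circumference is $q_Pw_P/\ep_P+O_{\eta,m,n}(1)$, which gives its area. If $n>0$, a leaf that enters through $b$ leaves through $a$. The same reasoning in $Q^\ep$ shows that it then returns to its starting point on $b$. These leaves fill $Q'$. We have now accounted for all but finitely many leaves.

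A vertical ray that enters a strip from a vertex of the left boundary ends at the lowest vertex of the right boundary with the same abscissa. Applying this to the initial points of $e$, $b$ and $a$ (only of $e$ when $n=0$) gives the new edges. The two sides of $P'$ are the vertical lines over $0$ and $-m\ep$, which gives its boundaries. Each new edge crosses a strip, so its length is comparable to $1/\ep$.
\end{proof}

Topologically, the new cores are the images of two fixed disjoint curves under the $N_P$--th and $N_Q$--th powers of the Dehn twists about $\gamma_P$ and $\gamma_Q$. In particular, if a new core crosses $Z^\ep$, then increasing $N_Z$ by one adds $\gamma_Z$ to its homology class.

\subsection{Three moves}
We use the rule in three ways. The new sea and island are written $S'$ and $I'$.
\[
\begin{array}{l|l|c|c|c|c}
\text{move}&\eta&P&Q&(m,n)&S'\\ \hline
\text{repeat}&\text{balanced}&S&I&(1,0)&P'\\
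\text{split}&\text{balanced}&S&I&(m,1)&P'\\
\text{merge}&\text{unbalanced}&I&S&(1,1)&Q'
\end{array}
\]
In a merge, $a$ and $b$ are the left and right boundaries of $S$, and we take $e$ to be the edge that runs from the zero on $b$ to the zero on $a$.

\begin{lem}\label{lem:moves}
For small $\ep$ the following hold.
\begin{enumerate}
\item After a repeat the form is balanced, $\Area(I')=\Area(I)+o(1)$, and $\Lambda(\eta_\ep)=\Lambda(\eta)+o(1)$.
\item After a split the form is unbalanced, and $\Area(I')=\Area(I)+\frac1{m+1}\Area(S)+o(1)$.
\item After a merge the form is balanced, and $\Area(I')=\frac12\Area(I)+o(1)$.
\item No edge survives a split followed by a merge.
\end{enumerate}
\end{lem}

\begin{proof}
The areas are given by Lemma~\ref{lem:rule}. In a repeat, $a$ and $b$ persist as edges and converge to the original ones as $\ep\to0$. So (1) follows from \eqref{eq:Lambda}.

For (2), name the zeros so that $a,b$ run from $p'$ to $p$ and $e,e^*$ run from $p$ to $p'$. By Lemma~\ref{lem:rule}, the right boundary of $P'$ is the loop $e_1$ at $p$, and its left boundary is the loop $e_2$ at $p'$. The other edges are $e_3$, from $p'$ to $p$, and $e^*$, from $p$ to $p'$.

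For (3), let $a$ be a loop at $p'$ and $b$ a loop at $p$. Then $e$ runs from $p$ to $p'$ and $e^*$ runs from $p'$ to $p$. This forces the right and left boundaries of $P=I$ to be $(a,e^*,e)$ and $(b,e,e^*)$. By Lemma~\ref{lem:rule}, the right and left boundaries of $P'$ are $(e_1,e^*)$ and $(e_2,e^*)$, and those of $Q'$ are $(e_2,e_3)$ and $(e_1,e_3)$. The edges $e_1,e_2$ run from $p$ to $p'$, and $e_3,e^*$ run from $p'$ to $p$. So the form is balanced.

Finally, the only edge that survives a split runs from $p$ to $p'$, and it is the edge $e$ of the next merge. This proves (4).
\end{proof}

\noindent{\bf Convention.} In each move, the leaves of $S'$ cross $S^\ep$ exactly once. If $\chi(\gamma_S)=1$, we can therefore choose $N_S$ so that $\chi(\gamma_{S'})=1$, and we always do so. The preimage $\widehat S$ of the sea in $\widehat M$ is then a single cylinder, whose leaves have period $d\,T(h)$.

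\section{Shear estimates}\label{sec:shear}

We first compute the shear of the closed leaves after a move. We then estimate the shear of orbit segments of every length. Throughout, $w'$ and $\widetilde T$ denote the width and the period function of the new sea $S'$.

\subsection{Closed leaves}
Suppose $\ep_Z>0$. A vertical segment of length $q_Z$ in $Z^\ep$ raises the level by $\ep_Z$. If it stays in a fixed compact range of levels, it is close to a closed leaf of $\eta$, so its shear is $T_Z'(h)+o(1)$. Adding these terms gives a Riemann sum. Hence a vertical segment $\ell\subset Z^\ep$ from level $h_1$ to level $h_2$ satisfies
\begin{equation}\label{eq:interior}
\ep_Z\shear(\ell)=T_Z(h_2)-T_Z(h_1)+o(1),
\end{equation}
uniformly for $h_1,h_2$ in a compact subset of $(0,w_Z)$. The next lemma adds the contribution from the boundary. It will be important that its error term does not depend on $\eta$.

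\begin{lem}\label{lem:profile}
Apply one of the three moves to $\eta$, and put
\[ \Lambda^*=\sum_Z\frac{w'}{\ep_Z}\big(T_Z(w_Z-\ep_Z)-T_Z(\ep_Z)\big),\]
where the sum is over those $Z\in\{S,I\}$ for which $S'$ crosses $Z^\ep$. If $\ep$ is small enough, depending on $\eta$ and $m$, then for all $s\in(0,1)$
\begin{equation}\label{eq:profile}
w'\,\widetilde T'(sw')=\Lambda^*-\frac{c^-(S')}s+\frac{c^+(S')}{1-s}+O(m).
\end{equation}
\end{lem}

\begin{proof}
Choose $r$, depending on $\eta$, smaller than half of each width, and so small that the boxes meet the edges only in their vertical radii. The boxes, and the function $\rho$ on them, are the same for $\eta_\ep$ as for $\eta$. Each horizontal radius of a box points from a corner into a cylinder $Z$, and it lies in $Z^\ep$ for small $\ep$.

Let $\ell$ be the closed leaf of $S'$ at level $sw'$. Fix $\delta\in(0,r)$, and cut $\ell$ at the levels $\delta$ and $w_Z-\delta$ of each $Z^\ep$ that it crosses. By \eqref{eq:interior}, the piece between these two levels has shear
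\[ \big(T_Z(w_Z-\delta)-T_Z(\delta)+o(1)\big)/\ep_Z. \]
The remaining pieces have total length $O_\eta(\delta/\ep)$. Their parts outside the boxes therefore contribute $O_\eta(\delta/\ep)$. A pass that is interrupted by a cut has $|x|\geq\delta/2$, so it contributes $O_{\eta,\delta}(1)$.

We sort the other passes by the horizontal radius that contains their midpoint. Consider a left corner $p$ of $Z$. In the strip covering $Z^\ep$, the lifts of its radius are horizontal segments whose left endpoints differ by multiples of $(-\ep_Z,q_Z)$. The lift of $\ell$ is a vertical line. So it meets them at distances
\[ x_p,\quad x_p+\ep_Z,\quad x_p+2\ep_Z,\ \ldots\qquad\text{with } 0<x_p<\ep_Z. \]
The passes before the cut are those at distance less than $\delta+O_{\eta,m}(\ep)$. By \eqref{eq:pass}, their total shear is
\[ -\frac{c_p}{x_p}-\frac{c_p}{\ep_Z}\Big(\log\frac{\delta}{\ep_Z}+O(1)\Big)+O_\eta(\delta/\ep). \]
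By \eqref{eq:Tprime}, $T_Z(\delta)-T_Z(\ep_Z)=-c^-(Z)\log(\delta/\ep_Z)+O_\eta(\delta)$. The left corners of $Z$ together therefore contribute
\[ \frac{T_Z(\delta)-T_Z(\ep_Z)}{\ep_Z}-\sum_p\frac{c_p}{x_p}+O(1/\ep)+O_\eta(\delta/\ep). \]
The right corners are treated in the same way, with the opposite sign. Now choose $\delta$ so small that the terms $O_\eta(\delta/\ep)$ add up to less than $1/\ep$, and then take $\ep$ small. We obtain
\[ \shear(\ell)=\frac{\Lambda^*}{w'}-\sum_{\text{left}}\frac{c_p}{x_p}+\sum_{\text{right}}\frac{c_p}{x_p}+O(1/\ep). \]

By \eqref{eq:periods}, the abscissae of the vertices of each strip differ by multiples of $\ep$. For a left corner, $x_p-sw'$ is therefore a nonnegative multiple of $\ep$. So either $x_p=sw'$ or $x_p\geq\ep$. Since $w'\leq\ep_Z$, the terms with $x_p=sw'$ correspond exactly to the left corners of $S'$. The left sum is thus $c^-(S')/(sw')+O(1/\ep)$, and the right sum is similar. Multiplying by $w'\leq m\ep$ proves the lemma.
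\end{proof}

From \eqref{eq:Tprime}, \eqref{eq:Lambda} and \eqref{eq:Delta} we find
\begin{equation}\label{eq:Lambdastar}
\Lambda^*=\begin{cases}
\frac{m}{m+n}\Lambda(\eta)+o(1)&\text{for a repeat or a split,}\\[3pt]
\frac12\Delta\log(1/\ep)+O_\eta(1)&\text{for a merge.}
\end{cases}
\end{equation}
Indeed, in a merge $w'=\ep_S=\ep$ and $\ep_I=2\ep$, so the island cancels only half of the contribution of the sea.

In every case $w'\Lambda^*\to0$. The mean of $\widetilde T$ is $\omega(S')/w'$, so integrating \eqref{eq:profile} gives, for each fixed $\kappa$,
\begin{equation}\label{eq:period}
w'\,\widetilde T=\omega(S')+o(1)\quad\text{uniformly on } S'[\kappa].
\end{equation}

After a repeat or a merge we have $m=1$ and $c^\pm(S')=c$. Integrating \eqref{eq:profile} over $[s,1-s]$ and letting $s\to0$ shows that $\Lambda(\eta_\ep)=\Lambda^*+O(1)$. There is therefore a constant $C_0$, depending only on the fixed data, with the following property.

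\begin{cor}\label{cor:regular}
Call a balanced form \emph{regular} if $\Area(S)>\frac13\Area(M)$ and
\begin{equation}\label{eq:regular}
\Big|\,wT'(sw)-\Lambda+\frac cs-\frac c{1-s}\,\Big|\leq C_0\qquad\text{for all } s\in(0,1).
\end{equation}
For small $\ep$, a repeat takes a regular form to a regular form. A merge takes any unbalanced form to a regular form, and in this case $|\Lambda(\eta_\ep)|\to\infty$ as $\ep\to0$.
\end{cor}

\noindent The condition on areas is supplied by Lemma~\ref{lem:moves}.

\subsection{Orbit segments of every length}
We say that a balanced or unbalanced form is \emph{$(\lambda,\kappa)$--sheared} if $|T'|>\lambda T$ on $S[\kappa]$.

\begin{prop}\label{prop:alltimes}
Given $\lambda\geq1$, $\kappa\in(0,\frac14)$ and $m$, there is a number $L(\lambda,\kappa,m)$, increasing in $m$, with the following property. Apply a move to $\eta$, and assume one of the following.
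\begin{enumerate}[(a)]
\item The move is a merge, and $\lambda'\geq\lambda$ and $\kappa'\in(0,\frac14)$ are arbitrary.
\item The move is a repeat or a split, $\eta$ is regular, $|\Lambda(\eta)|\geq L(\lambda,\kappa,m)$, and $(\lambda',\kappa')=(\lambda,\kappa)$.
\end{enumerate}
Then $\eta_\ep$ is $(\lambda',\kappa')$--sheared for small $\ep$.

If in addition $\eta$ is $(\lambda,\kappa)$--sheared, then there is a time $\tau=\tau(\eta,\lambda,\kappa)$ such that, for all small $\ep$ and all $t\geq\tau$, the flow of $\eta_\ep$ satisfies
\begin{equation}\label{eq:alltimes}
\omega\{|v_t|\leq\lambda t\}<2\omega(I)+\omega(I')+C\big(\sqrt\kappa+\sqrt{\kappa'}\big).
\end{equation}
\end{prop}

\begin{proof}
We first show that for small $\ep$,
\begin{equation}\label{eq:crossing}
|\shear(\ell)|>\lambda'\tim(\ell)
\end{equation}
for every vertical segment $\ell\subset S'[\kappa']$ that has both endpoints in $S^\ep[\kappa]$ and leaves $S^\ep$ at least once.

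Let $\ell$ leave $S^\ep$ exactly $j\geq1$ times, and let its endpoints have levels $s_1w$ and $s_2w$. The closed leaf containing $\ell$ crosses $S^\ep$ only once. So $\ell$ consists of $j$ full turns around that leaf, plus or minus the segment of $S^\ep$ between the two levels. By \eqref{eq:interior} and \eqref{eq:period},
\begin{align*}
w'\shear(\ell)&=j\,w'\widetilde T'+\frac{w'}{\ep_S}\big(T(s_2w)-T(s_1w)+o(1)\big),\\
w'\tim(\ell)&\leq2(j+1)\leq4j .
\end{align*}
In case (a), \eqref{eq:profile} and \eqref{eq:Lambdastar} give
\[ w'\shear(\ell)=\tfrac j2\Delta\log(1/\ep)+O_{\eta,\kappa,\kappa'}(j), \]
and \eqref{eq:crossing} follows. In case (b), \eqref{eq:regular} gives $T(s_2w)-T(s_1w)=\Lambda(s_2-s_1)+O(1/\kappa)$. Since $w'/\ep_S=m/(m+n)$, we obtain
\[ w'\shear(\ell)=\frac m{m+n}\,\Lambda\,(j+s_2-s_1)+O\big(j(m+1/\kappa)\big). \]
Here $m/(m+n)\geq\frac12$ and $j+s_2-s_1\geq j-1+2\kappa\geq2\kappa j$. So \eqref{eq:crossing} holds as soon as $\kappa|\Lambda|>4\lambda+C(m+1/\kappa)$, and this defines $L$.

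Taking $\ell$ to be a closed leaf in \eqref{eq:crossing} shows that $\eta_\ep$ is $(\lambda',\kappa')$--sheared.

Now suppose that $\eta$ is $(\lambda,\kappa)$--sheared. Choose $\kappa_1<\kappa$ and $\lambda_1>\lambda$ so that it is also $(\lambda_1,\kappa_1)$--sheared. The sign of $T'$ is constant on $S[\kappa_1]$, and we may assume that it is positive, the other case being identical. For the flow of $\eta$, the ratio $v_t/t$ converges to $T'/T$ uniformly on $S[\kappa_1]$. So there is $t_1$ with $v_{t_1}>\lambda_1t_1$ on $S[\kappa_1]$. For small $\ep$ the same inequality holds for the flow of $\eta_\ep$, and $S^\ep[\kappa]\subset S[\kappa_1]$.

Consider an orbit segment of $\eta_\ep$ of time $t$ that stays in $S^\ep$ and has both endpoints in $S^\ep[\kappa]$. The level is monotone along it, so it stays in $S^\ep[\kappa]$. Cutting it into pieces of time $t_1$ shows that its shear is at least $\lambda_1t-C_{\eta,\lambda,\kappa}$. This exceeds $\lambda t$ for all $t\geq\tau$, where $\tau$ depends neither on $\ep$ nor on the move.

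Together with \eqref{eq:crossing}, this proves that $|v_t(z)|>\lambda t$ whenever $t\geq\tau$, $z\in S'[\kappa']$, and both $z$ and $\varphi_tz$ lie in $S^\ep[\kappa]$. The flow preserves $\omega$, and $\omega(S^\ep[\kappa])\to\omega(S[\kappa])$. This gives \eqref{eq:alltimes}.
\end{proof}

\section{Mixing}\label{sec:mixing}

From now on all functions are defined on $\widehat M$. A \emph{test function} is a smooth function on $\widehat M$ that vanishes near the fixed points.

\begin{prop}\label{prop:mixing}
Let $\eta\in\B$. Suppose that its flow on $\widehat M$ is ergodic, and that $|v_t|/t\to\infty$ in measure as $t\to\infty$. Then the flow on $\widehat M$ is mixing.
\end{prop}

\begin{proof}
If $u$ is a test function, then so is $\int_0^su\circ\varphi_r\,dr$, and its derivative along $X$ is $u\circ\varphi_s-u$. By ergodicity, the functions $Xu$ are therefore dense in $L^2_0$. It suffices to prove that $\langle (Xu)\circ\varphi_t,f\rangle\to0$ for test functions $u$ and $f$.

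Fix a small $\delta>0$, let $t$ be large, and put $s_0=\delta^2/t$. By \eqref{eq:rho}, orbit segments of time $t$ have flat length at most $C_1t$ for a fixed constant $C_1$. Let $E$ be the set of points $z$ such that $D\geq2\delta/t$ on the vertical segment $\ell(z)$ of length $C_1t$ starting at $z$. The complement of $E$ has area $O(\delta)$. For $z\in E$ put $W(z)=\int_{\ell(z)}D^{-3}dy$. Then
\[ \int_EW\,dA\leq C_1t\int_{\{D\geq2\delta/t\}}D^{-3}\,dA\leq Ct^2/\delta. \]
After removing from $E$ a further set of area $O(\delta)$, we may assume that $s_0W\leq t$ on $E$.

Let $z_s$ be the horizontal translate of $z\in E$ by $s\in[0,s_0]$, and put $v(s)=v_t(z_s)$. Translating $\ell(z)$ by $s$ changes $D$ by a factor of at most two. So \eqref{eq:rho} and \eqref{eq:derivative} give
\[ |v'(s)|\leq CW(z)+\frac{Ct}\delta|v(s)|. \]
By Gronwall's inequality, $|v(s)-v(0)|\leq C(t+\delta|v(0)|)$ on $[0,s_0]$. Again by \eqref{eq:derivative},
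\[ \frac d{ds}u(\varphi_tz_s)=(Hu)(\varphi_tz_s)-v(s)\,(Xu)(\varphi_tz_s). \]
Let $Y(z)$ be the average of $(Xu)(\varphi_tz_s)$ over $s\in[0,s_0]$. Averaging the last identity and replacing $v(s)$ by $v(0)$, we get
\[ |Y(z)|\leq C_u\Big(\delta+\frac{t}{\delta^2|v_t(z)|}\Big)\qquad\text{for } z\in E. \]
By hypothesis the second term tends to zero in measure. The function $Y$ is defined almost everywhere and is bounded by $\|Xu\|_\infty$, so $\limsup_{t\to\infty}\int|Y|\,dA\leq C_u\delta$.

Horizontal translation preserves $dA$, and $f\rho$ is bounded and Lipschitz. Therefore
\[ \big|\langle (Xu)\circ\varphi_t,f\rangle\big|\leq C_f\int|Y|\,dA+C_{u,f}\,s_0. \]
Letting $t\to\infty$ and then $\delta\to0$ completes the proof.
\end{proof}

Ergodicity will come from the fact that the sea is thin. Let $\eta$ be regular and let $f$ be a test function. Let $G(h)$ be $1/d$ times the integral of $f\rho\,dy$ over the leaf of $\widehat S$ at level $h$. The time average of $f$ along that leaf is $G(h)/T(h)$. We have $|G'|\leq C_fq$ and $qw\leq C$, while $\int_0^wG\,dh=\int_{\widehat S}f\omega$. Hence
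\begin{equation}\label{eq:equi}
wG(h)=\int_{\widehat S}f\omega+O_f(w)\qquad\text{for all } h\in(0,w).
\end{equation}

\begin{lem}\label{lem:ergodic}
If $\eta$ is regular and $f$ is a test function of mean zero, then for some $t>0$
\[ \Big\|\frac1t\int_0^tf\circ\varphi_s\,ds\Big\|_{L^1}<C_f\big(w+\omega(I)\big). \]
\end{lem}

\begin{proof}
We have $wT\geq wq/C\geq1/C$, by \eqref{eq:rho} and regularity. Since $f$ has mean zero, $\int_{\widehat S}f\omega=O_f(\omega(I))$. So \eqref{eq:equi} shows that the time averages of $f$ on $\widehat S$ converge to a function of size $O_f(w+\omega(I))$. Over the island they are bounded by $\|f\|_\infty$. Now apply the bounded convergence theorem.
\end{proof}

\section{Nearly periodic annuli and the spectrum}\label{sec:spectrum}

\subsection{A criterion for singularity}
For $t>0$ and an integer $K\geq1$, put
\[ \Pi_{t,K}u=\frac1K\sum_{l=0}^{K-1}u\circ\varphi_{lt},\qquad \pi_{t,K}(\xi)=\frac1K\sum_{l=0}^{K-1}e^{ilt\xi}. \]
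Let $\nu$ be a Rajchman measure. Expanding the square shows that $\int|\pi_{t,K}|^2d\nu\to1/K$ as $t\to\infty$. In particular, for each $K$,
\begin{equation}\label{eq:fejer}
\int|\pi_{t,K}|^2\,d\nu\leq\frac2K\qquad\text{for all sufficiently large } t.
\end{equation}

\begin{prop}\label{prop:singular}
Suppose that for every $f$ in a dense subset of $L^2_0$ and every $\delta>0$ there are an integer $K$, times $t_1,\ldots,t_K$ that satisfy the inequality in \eqref{eq:fejer}, and functions $u_1,\ldots,u_K$ with
\[ \|u_j\|^2\leq\delta K\qquad\text{and}\qquad\Big\|f-\frac1K\sum_{j=1}^K\Pi_{t_j,K}u_j\Big\|\leq\delta. \]
Then every spectral measure of the flow is singular with respect to $\nu$.
\end{prop}

\begin{proof}
Suppose not. Applying a spectral projection, we find $F\neq0$ and a constant $A$ with $\sigma_F\leq A\nu$. Rajchman measures have no atoms, so $F\in L^2_0$. By the spectral theorem, $\|\Pi_{t_j,K}^*F\|^2\leq2A/K$. Hence $|\langle\Pi_{t_j,K}u_j,F\rangle|\leq\sqrt{2A\delta}$ for each $j$, and
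\[ |\langle f,F\rangle|\leq\sqrt{2A\delta}+\delta\|F\|. \]
Since $\delta$ is arbitrary, $F$ is orthogonal to a dense subset of $L_0^2$. This is a contradiction.
\end{proof}

\subsection{The annuli}
Near a critical point of $T$, an annulus of relative width $\mu$ stays nearly periodic for about $\mu^{-2}$ periods. What we need is that this is much more than $\mu^{-1}$.

\begin{lem}\label{lem:annulus}
Given $L>0$ and $k\geq1$, there are an integer $K$ and a number $\kappa_*>0$ with the following property. If $\eta$ is regular and $|\Lambda|\leq L$, then there is a closed annulus $R\subset S[\kappa_*]$, made of closed leaves, and a leaf of $R$ with period $T_0$, such that
\[ \omega(R)\geq\frac kK\qquad\text{and}\qquad|T-T_0|\leq\frac1{kK}\ \text{ on } R. \]
\end{lem}

\begin{proof}
Choose $\kappa_*<\frac18$ so that $\frac c{2\kappa_*}-\frac c{1-2\kappa_*}>L+C_0$. By \eqref{eq:regular}, $T'$ is negative on the left boundary of $S[2\kappa_*]$ and positive on the right. So $T'(h_0)=0$ at some level $h_0$ of $S[2\kappa_*]$. Put $T_0=T(h_0)$.

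Let $\ell$ be a leaf of $S[\kappa_*]$, and put $r=\kappa_*w/2$. The horizontal $r$--neighborhood of $\ell$ is an embedded annulus. On it $D\geq r$, and $D$ is within a factor of two of its value at the corresponding point of $\ell$. By \eqref{eq:rho},
\[ |T''|\leq C\int_\ell D^{-3}dy\leq\frac Cr\int_{\{D\geq r\}}D^{-3}dA\leq\frac C{(\kappa_*w)^2}. \]
For $\mu<\kappa_*$, let $R=\{|h-h_0|\leq\mu w\}$. Then $|T-T_0|\leq C\mu^2/\kappa_*^2$ on $R$. Also $\omega(R)\geq\mu/C$, because the sea has at least a third of the area. Put $K=\lceil\mu^{-3/2}\rceil$. Both required inequalities hold when $\mu$ is small in terms of $\kappa_*$ and $k$.
\end{proof}

Given such an annulus, let $\psi$ be the indicator function of its preimage in $\widehat M$, divided by $\omega(R)$. Put $t=d\,T_0$. Then $\int\psi\,\omega=1$ and $\|\psi\|^2\leq K/k$, and $\psi$ is invariant under the flow of $\eta$. For $0\leq l<K$, the map $\varphi_{lt}$ moves each point in the support of $\psi$ along its closed orbit by a time of at most $d/k$. So every test function $f$ satisfies the pointwise bound
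\begin{equation}\label{eq:rigid}
|\Pi_{t,K}(f\psi)-f\psi|\leq\frac{C_f}k\,\psi.
\end{equation}

The annuli obtained from successive repeats are nearly independent.

\begin{lem}\label{lem:independent}
Fix $L$ and $k$. Let $\eta$ be regular with $|\Lambda|<L$, let $\eta_\ep$ be obtained from it by a repeat, and let $\psi_\ep$ and $t_\ep$ be the function and the time just defined for $\eta_\ep$. Let $\psi$ be the function associated with any fixed annulus from Lemma~\ref{lem:annulus}, for any regular form. Then $t_\ep\to\infty$ as $\ep\to0$, and
\[ \limsup_{\ep\to0}\ \langle\psi,\psi_\ep\rangle\leq\frac1{\omega(S)}. \]
\end{lem}

\begin{proof}
For small $\ep$, the form $\eta_\ep$ is regular with $|\Lambda|<L$, so $\psi_\ep$ is defined. The new sea has width $\ep$, and $\omega(S')\to\omega(S)$ because the boundary of the island converges. By \eqref{eq:period}, $\ep\widetilde T=\omega(S)+o(1)$ on the annulus $R_\ep\subset S'[\kappa_*]$. In particular $t_\ep\to\infty$.

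Let $f\geq\psi$ be a test function. Applying \eqref{eq:equi} to $\eta_\ep$ gives
\[ \langle\psi,\psi_\ep\rangle\leq\langle f,\psi_\ep\rangle=\frac{\int_{R_\ep}G\,dh}{\int_{R_\ep}\widetilde T\,dh}\leq\frac{\int f\omega+o(1)}{\omega(S)+o(1)}. \]
The support of $\psi$ is compact and avoids the fixed points, so $\int f\omega$ can be taken arbitrarily close to $1$.
\end{proof}

\section{Construction}\label{sec:construction}

Fix a Rajchman measure $\nu$, and a sequence $f_1,f_2,\ldots$ of test functions of mean zero that is dense in $L^2_0$.

\subsection{Basic setup}
We construct forms $\eta_i$ and nested closed balls $\B_i\subset\B$, with $\eta_i$ in the interior of $\B_i$ and with radii tending to zero. The form $\eta_{i+1}$ is obtained from $\eta_i$ by a move, with $\ep$ so small that it lies in the interior of $\B_i$. To \emph{record} an open condition satisfied by $\eta_i$ means to choose $\B_i$ so small that the condition holds throughout $\B_i$. Only finitely many conditions are recorded at each step. The common point $\eta_\infty$ of the balls satisfies all of them.

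Conditions of the following three kinds are open in $\eta$.
\begin{enumerate}[(i)]
\item A strict upper bound for $\omega\{|v_t|\leq\lambda t\}$, for all $t$ in a compact interval. Indeed, this measure is upper semicontinuous in $(\eta,t)$.
\item A strict upper bound for the $L^1$ or $L^2$ distance from a fixed function to an average of another fixed function over a fixed bounded set of times. Indeed, the flow depends continuously on $\eta$ and preserves $\omega$.
\item The absence of vertical saddle connections of length at most $k$. Indeed, a limit of vertical saddle connections of bounded length is a chain of vertical saddle connections.
\end{enumerate}

\subsection{The stages}
Let $\eta_1$ be obtained from $\eta_0$ by a split. The remaining moves are grouped into stages $k=1,2,\ldots$. Stage $k$ starts from an unbalanced form and consists of one merge, many repeats, and one split with $m=k$. Put $\kappa_k=1/(k+4)$. Every form produced in stage $k$ will be $(k,\kappa_k)$--sheared.

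\medskip
\noindent{\bf The merge.} By Corollary~\ref{cor:regular} and Proposition~\ref{prop:alltimes}(a), we can take $\ep$ so small that the new form is regular and $(k,\kappa_k)$--sheared, has $w<1/k$, and satisfies
\[ |\Lambda|>L(k,\kappa_k,k)+1. \]
By Lemmas~\ref{lem:rule} and \ref{lem:moves}(4), all four of its edges are longer than $k$, provided that $\ep$ is small in this move and in the preceding split. We record that there is no vertical saddle connection of length at most $k$. We also record the inequality of Lemma~\ref{lem:ergodic} for each of $f_1,\ldots,f_k$, with the time $t$ and the right-hand side frozen at their present values.

\medskip
\noindent{\bf The repeats.} Let $K=K_k$ be given by Lemma~\ref{lem:annulus} for $k$ and for $L=|\Lambda|+1$, where $\Lambda$ is the value just obtained. Perform $K$ repeats. By Lemma~\ref{lem:moves}(1), we can arrange that $\Lambda$ changes by less than $1$ in total. By Corollary~\ref{cor:regular} and Proposition~\ref{prop:alltimes}(b), all the resulting forms are then regular and $(k,\kappa_k)$--sheared.

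Let $\psi_j$ and $t_j$ be the function and the time associated with the form produced by the $j$--th repeat, and let $S_{j-1}$ be the sea before that repeat. By Lemma~\ref{lem:independent}, we can arrange that $t_j$ satisfies the inequality in \eqref{eq:fejer}, and that
\begin{equation}\label{eq:pairs}
\langle\psi_{j'},\psi_j\rangle\leq\frac1{\omega(S_{j-1})}+\frac1k\qquad\text{for all } j'<j.
\end{equation}
After the $j$--th repeat we record that, for each $l\leq k$, the function $\Pi_{t_j,K}(f_l\psi_j)$ is within $1/k$ in $L^2$ of its value for the present flow.

\medskip
\noindent{\bf The split.} We perform a split with $m=k$. By Proposition~\ref{prop:alltimes}(b), the result is an unbalanced $(k,\kappa_k)$--sheared form, and this is the start of stage $k+1$.

\medskip
\noindent{\bf Conditions on every move.} We require that the errors $o(1)$ in the areas in Lemma~\ref{lem:moves} add up to less than $1/k$ during stage $k$. If $A_k$ is the area of the island after the merge of stage $k$, then $A_{k+1}\leq\frac12A_k+C/k$. So $A_k\to0$. Every island produced in stage $k$ has area at most $A_k+C/k$. Hence the maximum $\theta_k$ of $\omega(I)$ over these islands tends to zero.

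Put $\tau_1=0$. If $\eta_i$ is produced in stage $k$, let $\tau_i$ be the larger of $\tau(\eta_i,k,\kappa_k)$ and $\tau_{i-1}+1$. The next move falls under Proposition~\ref{prop:alltimes}. So we can arrange that $\eta_{i+1}$ satisfies \eqref{eq:alltimes}, with $\lambda=k$, for all $t\geq\tau_i$. Once $\eta_{i+1}$ is chosen, $\tau_{i+1}$ is determined. We then record that
\begin{equation}\label{eq:window}
\omega\{|v_t|\leq kt\}<C\big(\theta+\sqrt{\kappa_k}\big)\qquad\text{for all } t\in[\tau_i,\tau_{i+1}],
\end{equation}
where $\theta$ is the larger of the measures of the islands of $\eta_i$ and $\eta_{i+1}$.

Each move is subject to finitely many requirements, and all of them hold when $\ep$ is small enough. This completes the construction.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:rajchman}]
Consider the flow of $\eta_\infty$ on $\widehat M$. It is smooth, it preserves $\omega$, and its fixed points are nondegenerate saddles. By the conditions recorded at the merges, it has no saddle connections.

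By the same conditions, each $f_l$ has time averages of arbitrarily small $L^1$ norm. The conditional expectation of $f_l$ on the invariant sets has $L^1$ norm at most that of any time average, so it vanishes. Thus the flow is ergodic. The intervals in \eqref{eq:window} cover $[\tau_2,\infty)$, and $\theta\leq\theta_k+\theta_{k+1}\to0$. So $|v_t|/t\to\infty$ in measure, on $M$ and hence on $\widehat M$. By Proposition~\ref{prop:mixing}, the flow is mixing.

We now verify the hypothesis of Proposition~\ref{prop:singular} for $f=f_l$. Take a stage $k\geq l$, and put $u_j=f\psi_j$ and $\bar\psi=\frac1K\sum_j\psi_j$. Then
\[ \|u_j\|^2\leq\|f\|_\infty^2\,\frac Kk. \]
Since $\bar\psi$ has mean one and $\|\psi_j\|^2\leq K/k$, inequality \eqref{eq:pairs} gives
\[ \|\bar\psi-1\|^2=\frac1{K^2}\sum_{j,j'}\langle\psi_{j'},\psi_j\rangle-1\leq\frac2k+\frac1{1-\theta_k}-1, \]
which tends to zero as $k\to\infty$. By \eqref{eq:rigid} and the conditions recorded at the repeats, the flow of $\eta_\infty$ satisfies
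\[ \Big\|f-\frac1K\sum_{j=1}^K\Pi_{t_j,K}u_j\Big\|\leq\frac1k+\frac{C_f}k\|\bar\psi\|+\|f\|_\infty\|\bar\psi-1\|. \]
This also tends to zero. So every spectral measure is singular with respect to $\nu$.

Taking $\nu$ to be a Gaussian measure proves Theorem~\ref{thm:main}. Taking it to be the average of a Gaussian measure and a given Rajchman measure proves Theorem~\ref{thm:rajchman}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The time-one map of the flow in Theorem~\ref{thm:main} is mixing. Its spectral measures are the images of those of the flow under $\xi\mapsto e^{i\xi}$, so they are singular. Host \cite{Host} proved that a mixing transformation with singular spectrum is mixing of all orders. This gives (1).

For a mixing flow on a standard probability space, the maximal spectral type on functions of mean zero is represented by the spectral measure of a single such function. That measure is a Rajchman measure, so (2) follows from Theorem~\ref{thm:rajchman}. A countable convex combination of Rajchman measures is again a Rajchman measure. Therefore no countable family of pairwise spectrally disjoint examples is maximal, and (3) follows from Zorn's lemma.
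\end{proof}

\begin{thebibliography}{BLMR20}

\bibitem[AK70]{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem[BLMR20]{BLMR} J.~Brock, C.~Leininger, B.~Modami, and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal nonuniquely ergodic vertical foliation, II}, J. Reine Angew. Math. \textbf{758} (2020), 1--66.

\bibitem[CFKU21]{CFKU} J.~Chaika, K.~Fr\k{a}czek, A.~Kanigowski, and C.~Ulcigrai, \emph{Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders}, Comm. Math. Phys. \textbf{381} (2021), 1369--1407.

\bibitem[CW19]{CW} J.~Chaika and A.~Wright, \emph{A smooth mixing flow on a surface with nondegenerate fixed points}, J. Amer. Math. Soc. \textbf{32} (2019), 81--117.

\bibitem[Fay06]{Fay} B.~Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. \textbf{132} (2006), 371--391.

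\bibitem[FFK21]{FFK} B.~Fayad, G.~Forni, and A.~Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. \textbf{34} (2021), 747--813.

\bibitem[FKU25]{FKU} K.~Fr\k{a}czek, A.~Kanigowski, and C.~Ulcigrai, \emph{Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus}, arXiv:2505.13193.

\bibitem[FL03]{FL} K.~Fr\k{a}czek and M.~Lema\'nczyk, \emph{On symmetric logarithm and some old examples in smooth ergodic theory}, Fund. Math. \textbf{180} (2003), 241--255.

\bibitem[FU12]{FU} G.~Forni and C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. \textbf{6} (2012), 251--273.

\bibitem[Hos91]{Host} B.~Host, \emph{Mixing of all orders and pairwise independent joinings of systems with singular spectrum}, Israel J. Math. \textbf{76} (1991), 289--298.

\bibitem[Koc75]{Koc} A.~V. Kochergin, \emph{On mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. \textbf{96} (1975), 471--502.

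\bibitem[KT06]{KT} A.~Katok and J.-P. Thouvenot, \emph{Spectral properties and combinatorial constructions in ergodic theory}, Handbook of dynamical systems, Vol. 1B, Elsevier, 2006, 649--743.

\bibitem[LLR18]{LLR} C.~Leininger, A.~Lenzhen, and K.~Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal non-uniquely ergodic vertical foliation}, J. Reine Angew. Math. \textbf{737} (2018), 1--32.

\bibitem[Rav17]{Rav} D.~Ravotti, \emph{Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e \textbf{18} (2017), 3815--3861.

\bibitem[SK92]{SK} Ya.~G. Sinai and K.~M. Khanin, \emph{Mixing for some classes of special flows over rotations of the circle}, Funct. Anal. Appl. \textbf{26} (1992), 155--169.

\bibitem[Ulc11]{Ulc} C.~Ulcigrai, \emph{Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. (2) \textbf{173} (2011), 1743--1778.

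\bibitem[Ulc22]{UlcICM} C.~Ulcigrai, \emph{Dynamics and `arithmetics' of higher genus surface flows}, arXiv:2207.06404.

\bibitem[Zor06]{Zor} A.~Zorich, \emph{Flat surfaces}, Frontiers in number theory, physics, and geometry I, Springer, 2006, 437--583.

\end{thebibliography}

\end{document}
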